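# Tolerant testing up to list-decoding capacity with constantly many queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rate $R$ and every $\varepsilon>0$ we construct codes over a constant alphabet that are list-decodable to radius $1-R-\varepsilon$. Throughout that radius, the distance of a word from the code can be estimated to any constant precision with $O(1)$ non-adaptive queries. We also construct asymptotically good binary codes for which the distance of *every* word can be estimated to within $\varepsilon$ with $O(1)$ queries. In the streaming model we obtain a $(1+\tau)$-approximation, from a single error up to capacity, in one pass and $O(\log^2N)$ space.

## 1. Introduction

Let $\operatorname{dist}$ denote relative Hamming distance and $N$ the block length. An $(\varepsilon_1,\varepsilon_2)$-*tolerant tester* for a code $\mathcal C$ distinguishes $\operatorname{dist}(y,\mathcal C)\le\varepsilon_1$ from $\operatorname{dist}(y,\mathcal C)\ge\varepsilon_2$ [GR]. Rudra and Uurtamo [RU] asked whether asymptotically good codes can be tolerantly tested in one pass and polylogarithmic space. Their motivation was the harder question of doing so with constantly many non-adaptive queries.

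### Previous results

* **Streaming.** For Reed–Solomon codes of dimension $k$, [RU] distinguish $e$ from $2e$ errors in space $O(e\log^2N)$ when $e(e+k)=O(N)$. For a small constant fraction of errors they obtain good codes testable in space $N^{\varepsilon}$.
* **Good locally testable codes (LTCs).** These were constructed by Dinur, Evra, Livne, Lubotzky and Mozes [DELLM] and by Panteleev and Kalachev [PK]. Their tests are tolerant when $\varepsilon_1\le c\,\varepsilon_2$ for a small constant $c$. This answers the question of [RU] at low noise.
* **High noise.** Kopparty and Saraf [KS] test from $1/2-\varepsilon$ errors with $O(1)$ queries, for codes of rate $O(\log N/N)$.
* **Local list decoding.** At capacity, [KRSW] use about $\exp(\log^{3/4}N)$ queries. Dikstein, Hopkins, Impagliazzo and Pitassi [DHIP] achieve approximate local list decoding from $1/2-\varepsilon$ errors with polylogarithmically many queries and rate $\exp(-O(\varepsilon^{-3}))$. They also prove an $\Omega(\log N)$ query lower bound for that task, for locally computable codes of constant rate.
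* **Low-soundness agreement tests.** The tests of [BLM, DDL, OS] show that noticeable acceptance implies some agreement with a direct-product encoding. They do not determine the distance, and such encodings have small rate. The recent preprint [DOV] applies coboundary expansion to LTCs and PCPs; I have not been able to compare with its precise statements.

To my knowledge, no constant-rate code was known to admit constant-query distance estimation beyond the unique-decoding radius. We obtain it up to list-decoding capacity, at every rate.

### Results

**Theorem 1.** Let $R,\varepsilon>0$ with $\rho=1-R-\varepsilon>0$. There is an explicit infinite family of $\mathbb F_2$-linear codes $\mathcal C$ over a fixed alphabet, of rate at least $R$, such that:

(a) $\mathcal C$ has distance at least $\rho$, and every ball of radius $\rho$ contains $O(1)$ codewords.

(b) $\mathcal C$ has an $O(1)$-query test that accepts all codewords and rejects each $y$ with probability $\Omega(\operatorname{dist}(y,\mathcal C))$.

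(c) For every $\tau>0$, a non-adaptive algorithm making $O_\tau(1)$ queries to any word $y$ outputs, with probability at least $2/3$, a number within $\tau$ of
$$\Delta(y):=\min\{\operatorname{dist}(y,\mathcal C),\rho\}.$$

The code does not depend on $\tau$. So one family is $(\varepsilon_1,\varepsilon_2)$-tolerantly testable for all constants $\varepsilon_1<\varepsilon_2$ with $\varepsilon_1<1-R-\varepsilon$.

**Theorem 2.** For every $0<\varepsilon<1/2$ there is an explicit family of binary linear codes of rate $\Omega(\varepsilon^3)$ satisfying (a)–(c) with $\rho=1/2-\varepsilon$. In particular, the distance of every word can be estimated to within $3\varepsilon$ with $O(1)$ queries.

**Theorem 3.** For the codes of Theorem 1 and every $\tau>0$, a one-pass algorithm using $O_\tau(\log^2N)$ bits outputs $(1\pm\tau)\Delta(y)$ with probability at least $2/3$.

The codes are explicit, but the estimator comes from a compactness argument. It consults a finite table independent of $N$, and we give no explicit bound on the constant in (c).

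### Idea of the proof

Coordinates are elements of a finite quotient of an infinite group $\Gamma$. Seen from a random coordinate, received words and nearby codewords converge to a random pair $(Y,X)$ of infinite words. The proof has three parts.

1. We design high-rate constraints under which, given $Y$, only boundedly many values of $X$ are possible. This is the main step, and it uses Kazhdan's property (T).
2. Any other word $y'$ with the same local statistics then carries an approximate finite cover formed by these possibilities. Coboundary expansion splits the cover into global sheets.
3. Local testability rounds a sheet to a true codeword near $y'$.

Hence the distance is determined by local statistics, which can be sampled. The link between lists, covers and coboundary expansion comes from agreement testing [DM, GK, BLM, DDL]. Estimating a parameter by proving its continuity under local limits follows Elek [El].

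## 2. Tools

### 2.1 The groups

Let $n\ge3$ and let $p>16$ be prime. Matrix indices are taken modulo $n+1$. Let $U_j$ be the group of elementary matrices $e_{j,j+1}(f)$ with $f\in\mathbb F_p[t]$ and $\deg f\le3$. For a set $I$ of indices put $U_I=\langle U_j:j\in I\rangle$. Together the $U_j$ generate $\Gamma=\mathrm{SL}_{n+1}(\mathbb F_p[t])$. Define
$$K_i=\langle U_h:h\ne i\rangle,\qquad K_{ij}=\langle U_h:h\ne i,j\rangle .$$
Up to a cyclic shift of indices, $K_i$ consists of unitriangular matrices with entries of degree at most $3n$. So the $K_i$ are finite $p$-groups of a common order $b$.

For $s>3n$ let $G=G_s=\mathrm{SL}_{n+1}(\mathbb F_p[t]/t^s)$. The reduction $\Gamma\to G$ is onto, and it is injective on $\bigcup_iK_i$. Put $\bar G=G_{3n+1}$. The image $\bar g\in\bar G$ is the *label* of $g\in G$. Let $\Gamma_0$ and $H$ be the kernels of $\Gamma\to\bar G$ and $G\to\bar G$. Then $|H|=|G|/|\bar G|=\Omega(|G|)$. Throughout, implied constants are independent of $s$.

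The *coset complex* of $G_s$ has the cosets $K_ig$ as vertices and the sets $\{K_0g,\dots,K_ng\}$ as maximal faces. It has bounded degree. We use the main theorem of Kaufman, Oppenheim and Weinberger; see [OS] for this description of their complexes.

**Fact A** [KOW]. Fix $n\ge3$ and a finite group $S$. For all sufficiently large primes $p$ the following holds uniformly in $s$. Let $\chi(u,v)=\chi(v,u)^{-1}\in S$ label the oriented edges, and suppose $\chi(u,v)\chi(v,w)\chi(w,u)=1$ on all but a $\zeta$ fraction of triangles. Then there is an $S$-valued function $\psi$ on vertices with $\chi(u,v)=\psi(u)\psi(v)^{-1}$ on all but an $O(\zeta)$ fraction of edges.

In a unitary representation, let $P_j$ and $P_I$ be the orthogonal projections onto the vectors fixed by $U_j$ and $U_I$. Define $P_K$ likewise for a subgroup $K$. The next lemma is the angle method of [DJ, EJ].

**Lemma 4.** There is $\lambda=\lambda(n,p)$, tending to $0$ as $p\to\infty$ for fixed $n$, such that:

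(a) $\|f-P_If\|^2\le2\sum_{j\in I}\|f-P_jf\|^2$ in every unitary representation of $U_I$.

(b) $\|P_IP_J-P_{I\cup J}\|\le\lambda$ in every unitary representation of $U_{I\cup J}$.

*Proof.* Put $c=p^{-1/2}$ and $Q_j=1-P_j$. Unless $i,j$ are cyclically adjacent, $U_i$ and $U_j$ commute. If they are adjacent, they generate a finite $p$-group with central commutators. In an irreducible representation of that group, $uv=\beta(u,v)vu$ for a bicharacter $\beta$ on $U_i\times U_j$.

If $\beta$ is trivial, then $P_iP_j=P_{\{i,j\}}$. Otherwise $P_{\{i,j\}}=0$, and $P_ivP_i=0$ unless $\beta(\cdot,v)\equiv1$. The latter holds for at most a $1/p$ fraction of $v$, so $\|P_iP_jP_i\|\le1/p$. In all cases $\|P_iP_j-P_{\{i,j\}}\|\le c$.

Thus the nonzero spectrum of $Q_i+Q_j$ is at least $1-c$, which gives $Q_iQ_j+Q_jQ_i\succeq-c(Q_i+Q_j)$. For commuting pairs, $Q_iQ_j\succeq0$. So $Q=\sum_{j\in I}Q_j$ satisfies $Q^2\succeq(1-2c)Q\succeq Q/2$. This proves (a).

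Let $T$ be a product of at most $2(n+1)$ projections $P_j$ whose indices make up $I$. Commutators of these projections have norm at most $2c$, so $\|Q_jT\|\le4(n+1)c$ for $j\in I$. Since $P_IT=P_I$, part (a) gives $\|T-P_I\|=O_n(c)$. Apply this to a product for $I$, a product for $J$, and their concatenation to get (b). ∎

By (a), $\Gamma$ has property (T), and hence so does its finite-index subgroup $\Gamma_0$ [BHV]. Take powers of a lazy random walk. Then for any $\lambda'>0$, each of these two groups contains a finite list of elements whose average is within $\lambda'$, in operator norm, of the projection onto its fixed vectors, in every unitary representation. Call such a list *$\lambda'$-expanding*.

### 2.2 Codes of constant size

**Fact B** [DELLM, §5]. For each $r<1$ there are $\delta_0,\kappa>0$ and $d_0$ with the following property. For every large multiple $d$ of $d_0$ there is a linear code $C_0\subseteq\mathbb F_2^d$ of rate at least $r$ and distance at least $\delta_0$. Moreover, if the rows of a $d\times d$ matrix $u$ and the columns of a $d\times d$ matrix $u'$ lie in $C_0$, then some $w\in C_0\otimes C_0$ satisfies
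$$\#\{\text{rows where }w\ne u\}+\#\{\text{columns where }w\ne u'\}\le \frac{|u-u'|}{\kappa d}.$$
Here $|\cdot|$ is Hamming weight.

The next lemma is the argument of Zyablov and Pinsker [ZP].

**Lemma 5.** Fix $r,\theta>0$ with $r+\theta\le1$, and fix $\ell^*$. For all large $w$, every length $D$ and every $k\le rwD$, there is a linear map $E:\mathbb F_2^k\to(\mathbb F_2^w)^D$ such that:

(i) For $x\ne0$, the word $E(x)$ has fewer than $(r+\theta)D$ zero symbols.

(ii) For every $\ell\le\ell^*$ and all lists $S_1,\dots,S_D$ of size at most $\ell$, at most $2^{4\ell/\theta}$ messages $x$ have $E(x)_i\in S_i$ for at least $(r+\theta)D$ indices.

*Proof.* Choose $E$ at random, with $w$ so large that $2\ell^*\le2^{\theta w/2}$. For fixed lists, a nonzero message meets the condition in (ii) with probability at most
$$(2\ell)^D2^{-(r+\theta)wD}\le2^{-k}2^{-\theta wD/2}.$$
Taking every list to be $\{0\}$ shows that (i) holds with high probability.

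Linearly independent messages have independent images, and there are at most $2^{w\ell D}$ choices of lists of size $\ell$. So, except with probability $2^{-w\ell D}$, no choice of lists admits $\lceil4\ell/\theta\rceil$ independent messages. A union bound over $\ell$ finishes the proof. ∎

## 3. The outer code

### 3.1 Parameters and definition

Fix $\gamma\in(0,1)$ and a list size $\ell$. As functions of $n$, put
$$\theta=\frac{\gamma}{12(n+1)},\quad \eta=\frac{\theta^2}{64(n+1)},\quad L_0=\lceil2^{4\ell/\theta}\rceil,\quad L=2L_0^{n+1},\quad L'=2^{4L^2/\theta^2}.$$
Make the following choices in order.

1. Choose $n\ge3$ with $L_0^2(\ln(2/\theta)/n)^n\le\eta/3$. This is possible because $L_0=2^{O(n)}$.
2. Choose a prime $p>L'$ such that $L_0^2n\lambda\le\eta/3$ and Fact A holds for $\mathrm{Sym}(M)$ for all $M\le L$. In particular $n\lambda\le\theta/2$ and $\lambda<\theta^2/2$.
3. Put $\delta=\eta/(3b)$.
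4. Apply Fact B with $r=1-\gamma/8$, and put $\lambda_0=\min(\kappa/4,\delta_0/8)$. Take a $\lambda_0$-expanding list $a_1,\dots,a_d$ in $\Gamma_0$, repeating it so that Fact B applies to $d$.
5. Let $m$ be any sufficiently large integer and $\Sigma=\mathbb F_2^m$.

Lemma 5, with $r=1-2\theta$ and $\ell^*=L$, gives a code $B\subseteq\Sigma^b$ of rate at least $1-3\theta$ and distance at least $\theta$. For $\ell'\le L$, any product of lists of size $\ell'$ contains at most $2^{4\ell'/\theta}$ of its words.

**The coset code.** Fix an ordering of each left coset and each right coset of each $K_i$ in $\bar G$. Through labels, this orders the corresponding cosets in $G$. Let $\mathcal A\subseteq\Sigma^G$ consist of the words whose restrictions to all cosets $K_ig$ and $gK_i$ lie in $B$. Its redundancy is at most $2(n+1)\cdot3\theta=\gamma/2$.

**The square code.** The *left graph* is the bipartite multigraph on two copies of $G$ in which edge $(g,i)$ joins $g$ to $a_ig$. In the *right graph*, edge $(g,j)$ joins $g$ to $ga_j$. Let $\mathcal T_{\rm left},\mathcal T_{\rm right}\subseteq\mathbb F_2^{G\times[d]}$ consist of the edge labellings whose view at every vertex lies in $C_0$. Let $\mathcal T$ consist of the binary arrays $x(g,i,j)$ with $x(\cdot,\cdot,j)\in\mathcal T_{\rm left}$ and $x(\cdot,i,\cdot)\in\mathcal T_{\rm right}$ for all $i,j$.

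**The outer code.** Let $\mathcal O\subseteq(\Sigma^{d\times d})^G$ consist of the arrays $c(g,i,j)\in\Sigma$ such that

* each of the $m$ bit planes lies in $\mathcal T$, and
* each *slice* $c(\cdot,i,j)$ lies in $\mathcal A$.

Counting constraints shows that $\mathcal O$ has rate at least $1-\gamma$.

### 3.2 Distance and local testability

For nonnegative functions $f,f'$ on the two sides of either graph, expansion gives
$$\frac1d\sum_{\text{edges }uv}f(u)f'(v)\le\lambda_0\|f\|_2\|f'\|_2+\frac{\|f\|_1\|f'\|_1}{|H|}.\tag{1}$$
Norms in this subsection use counting measure. Applying (1) to indicator functions gives:

$(*)$ If $S$ lies on one side and $|S|\le\delta_0|H|/4$, then at most $|S|/4$ vertices send $\delta_0d/2$ or more edges into $S$.

Apply $(*)$ to the smaller of the two vertex supports of a nonzero word of $\mathcal T_{\rm left}$ or $\mathcal T_{\rm right}$. Both supports must have size greater than $\delta_0|H|/4$. So $\mathcal O$ has distance greater than $\delta_0/(4|\bar G|)$, independently of $m$.

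Each defining parity check of $\mathcal O$ involves $O(1)$ bits, and each bit lies in $O(1)$ checks.

**Lemma 6.** A word violating $v$ checks of $\mathcal O$ can be made a codeword by changing $O(v)$ symbols.

*Proof.* We first prove this for $\mathcal T$, by the argument of [DELLM]. View $(g,i,j)$ as a square with corners $(a_i^\alpha ga_j^\beta,\alpha,\beta)$, where $\alpha,\beta\in\{0,1\}$. The edges form two copies of the left graph and two of the right graph. The squares at a vertex form a $d\times d$ matrix, whose rows and columns correspond to the edges at that vertex.

Give each vertex an *opinion* in $C_0\otimes C_0$. This is its view of the word if that view is valid, and zero otherwise. An edge is *disputed* if its endpoints disagree on a square containing it. Initially $O(v)$ edges are disputed. Change one opinion at a time as long as this lowers the number of disputed edges. This takes $O(v)$ steps. Let $\mathcal R$ be the final set of disputed edges, and let $f(u)$ count those at $u$.

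The neighbours of $u$ supply a matrix of row opinions and a matrix of column opinions. Wherever these differ, the square has a disputed edge not touching $u$. Local minimality and Fact B give
$$\kappa d\,f(u)\le\sum_{\text{edges }uu'}f(u').$$
Multiply by $f(u)$, sum over $u$, and apply (1). This gives $\kappa\|f\|_2^2\le2\lambda_0\|f\|_2^2+2|\mathcal R|^2/|H|$, so
$$\|f\|_2^2\le\frac{4|\mathcal R|^2}{\kappa|H|}.$$

The endpoints of a disputed edge disagree on at least $\delta_0d$ squares. Each such square has another disputed edge, adjacent or opposite to the first. The adjacent cases total at most $\|f\|_2^2$. Among edges of a fixed direction and index, being opposite in a square defines a copy of the left or right graph. So (1) bounds the opposite cases, and
$$\delta_0d|\mathcal R|\le\|f\|_2^2+d\bigl(\lambda_0|\mathcal R|+|\mathcal R|^2/|H|\bigr).$$
Hence either $\mathcal R=\emptyset$ or $|\mathcal R|=\Omega(|G|)$. In the first case the opinions define a codeword within $O(v)$ changes. In the second case $v=\Omega(|G|)$ and the claim is trivial.

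Now take a word violating $v$ checks of $\mathcal O$, and correct each bit plane into $\mathcal T$. The resulting word $c$ violates $O(v)$ checks of $\mathcal A$. A check on a coset $Kg$, where $K$ is one of $K_0,\dots,K_n$, has the form
$$\sum_{k\in K}\langle\beta_k,c(kg,i,j)\rangle=0 .$$
The same check is imposed for all $j$ and all $g$ with the same label. Fix $i$. Let $z(g,j)$ be this sum when $g$ has that label, and zero otherwise.

The code $\mathcal T_{\rm right}$ is closed under left translation, and under zeroing a word outside a coset of $H$. So $z\in\mathcal T_{\rm right}$, and $z$ is either zero or has weight $\Omega(|G|)$. Checks on cosets $gK$ are handled symmetrically, using $\mathcal T_{\rm left}$. Thus either $c\in\mathcal O$ or $v=\Omega(|G|)$. ∎

## 4. Finitely many possibilities in the limit

### 4.1 Local limits

The group $\Lambda=\Gamma\times\Gamma$ acts on $G_s$ by $(\alpha,\beta)g=\alpha g\beta^{-1}$. We identify $\Gamma$ with $\Gamma\times1$, and call its action the *left* action.

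For a word $y:G_s\to\Omega$ over a finite alphabet, define $y^g\in\Omega^\Lambda$ by $y^g(\omega)=y(\omega g)$. For uniform $g$, the law of $y^g$ is invariant under the shifts $(\omega Y)(\omega')=Y(\omega'\omega)$. For words $y_k$ on $G_{s_k}$ with $s_k\to\infty$, write $y_k\to Y$ if these laws converge to the law of $Y$ on every finite window. Every such sequence has a convergent subsequence.

Every such limit is ergodic under the left action. Indeed, Lemma 4(a) on $G_s$ gives $\operatorname{Var}f\le2\sum_j\|f-P_jf\|^2$. This passes to the limit for functions of finitely many coordinates, and then by density to all of $L^2$.

A *list word* $y$ records at each $g$ the label $\bar g$, a subset of $\Sigma$ of size at most $\ell$, and possibly other data. A word $x\in\mathcal A$ *fits* $y$ if $x(g)$ lies in the list at $g$ for at least a $1-\delta$ fraction of $g$.

Call $(Y,X)$ *admissible* if it is a limit in law of pairs $(y^g,x^g)$, where $x$ fits $y$ and $g$ is uniform. Here $x$ may be random and independent of $g$, and constant sequences are allowed. An admissible pair has three properties:

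* Its law is invariant.
* Almost surely $X$ satisfies all the coset constraints, with orderings determined by $Y$.
* Each coordinate of $X$ lies in its list with probability at least $1-\delta$.

Let $X'$ be a conditionally independent copy of $X$ given $Y$. The law of $(Y,X,X')$ is invariant, so $\Lambda$ acts unitarily on its $L^2$ space. For $W\subseteq\Lambda$ define
$$q_W=\Pr\bigl[X'|_W=X|_W\ \big|\ Y,X\bigr].$$
This is the conditional probability, given $Y$, of the true pattern on $W$. For finite $W$ it is positive almost surely.

### 4.2 The left action

**Lemma 7.** If $S\subseteq K_j$ has density at least $\theta$, then for uniform $k\in K_j$,
$$\Pr[K_{ij}k\cap S=\emptyset\text{ for all }i\ne j]\le(\ln(2/\theta)/n)^n+n\lambda .$$

*Proof.* For $i\ne j$ let $f_i:K_j\to[0,1]$ be left-invariant under $K_{ij}$. Any product of the other functions $f_{i'}$ is invariant under $U_i$. Splitting off one factor at a time with Lemma 4(b) gives
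$$\Bigl|\mathbb E\prod_i f_i-\prod_i\mathbb Ef_i\Bigr|\le n\lambda.$$

Let $\alpha_i$ be the density of $K_{ij}S$. These sets all contain $S$, so $\prod\alpha_i\ge\theta-n\lambda\ge\theta/2$. Hence $\sum(1-\alpha_i)\le\ln(2/\theta)$. The event in the lemma is that $k$ lies in none of these sets. Its probability is at most $\prod(1-\alpha_i)+n\lambda$. Now apply AM–GM. ∎

**Proposition 8.** For every admissible pair, $\Pr[q_\Gamma\ge1/L]>0$.

*Proof.* Put $V=\bigcup_iK_i$ and $V_j=\bigcup_{i\ne j}K_i$.

*Step 1: $X|_V$ can be guessed from $(Y,X|_{V_j})$ with error at most $\eta$.*

At most $L_0$ local codewords on $K_j$ lie in the lists given by $Y$. Except with probability $b\delta$, the pattern $X|_{K_j}$ is one of them. It is then determined by $X|_{V_j}$, unless two of these candidates agree on $\bigcup_{i\neq j}K_{ij}$.

Shift $Y$ by a uniform $k\in K_j$, which preserves its law. The last event becomes the event that two candidates for the unshifted $Y$ agree on $\bigcup_{i\ne j}K_{ij}k$. Distinct candidates differ on a set of density at least $\theta$. By Lemma 7, the total error is at most
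$$b\delta+L_0^2\bigl((\ln(2/\theta)/n)^n+n\lambda\bigr)\le\eta .$$

*Step 2: an almost invariant vector.* Define
$$F=\frac{\mathbf 1[X|_V=X'|_V]}{\sqrt{q_V}},\qquad F_j=\frac{\mathbf 1[X|_{V_j}=X'|_{V_j}]}{\sqrt{q_{V_j}}}.$$
These are unit vectors. Since $V_ju=V_j$ for $u\in U_j$, the vector $F_j$ is fixed by $U_j$. Moreover
$$\langle F,F_j\rangle=\mathbb E\sqrt{q_V/q_{V_j}}\ \ge\ \mathbb E[q_V/q_{V_j}]\ \ge\ (1-\eta)^2 .$$
For the last inequality, $\mathbb E[q_V/q_{V_j}]$ is the mean collision probability of $X|_V$ given $(Y,X|_{V_j})$. This is at least the square of the success probability in Step 1.

It follows that $\|F-P_jF\|^2\le\|F-F_j\|^2\le4\eta$. By Lemma 4(a),
$$\|F-P_\Gamma F\|^2\le8(n+1)\eta=\theta^2/8.\tag{2}$$

*Step 3: distinct solutions differ often.* Let $Z=\{X|_\Gamma=X'|_\Gamma\}$, $f=\mathbf 1[X(1)\ne X'(1)]$ and $h=P_\Gamma f$. Recall that $P_\Gamma$ is conditional expectation on the left-invariant events. We claim that $h\ge\theta^2/2$ almost surely outside $Z$.

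On the invariant event $\{h=0\}$ all left translates of $f$ vanish, so $Z$ holds. It remains to show that $A=\{0<h<\theta^2/2\}$ is null. Put $f_A=f\mathbf 1_A$. By the distance of $B$, we have $P_{K_i}f_A\ge\theta$ wherever $f_A=1$. Since $K_0$ and $K_1$ generate $\Gamma$, Lemma 4(b) gives
$$\theta^2\,\mathbb Ef_A\le\langle P_{K_0}f_A,P_{K_1}f_A\rangle\le\mathbb E[h^2\mathbf 1_A]+\lambda\,\mathbb Ef_A\le(\theta^2/2+\lambda)\,\mathbb Ef_A .$$
As $\lambda<\theta^2/2$, we get $\mathbb E[h\mathbf 1_A]=\mathbb Ef_A=0$. This proves the claim.

*Step 4: conclusion.* The function $F$ vanishes where $f=1$. Conditional Cauchy–Schwarz therefore gives $(P_\Gamma F)^2\le(1-h)P_\Gamma(F^2)$. Hence
$$\|F-P_\Gamma F\|^2\ge\mathbb E[hF^2]\ge\tfrac{\theta^2}2\,\mathbb E[F^2\mathbf 1_{Z^c}].$$
Together with (2), this yields
$$\mathbb E[q_\Gamma/q_V]=\mathbb E[F^2\mathbf 1_Z]\ge3/4.\tag{3}$$

Let $\mathcal E$ be the event that $X$ lies in the lists throughout $V$. It fails with probability at most $(n+1)b\delta<1/4$. On $\mathcal E$, the pattern $X|_V$ is one of at most $L_0^{n+1}$ patterns determined by $Y$. So $\mathbb E[\mathbf 1_{\mathcal E}/q_V]\le L_0^{n+1}=L/2$. Also $q_\Gamma\le q_V$ always. If $q_\Gamma<1/L$ almost surely, the left side of (3) would be less than $1/4+1/2$, a contradiction. ∎

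**Corollary 9.** At most $L$ words of $\mathcal A$ fit a given list word.

*Proof.* Let $y(g)$ also record $g$, and choose $x$ uniformly among the $J$ words that fit $y$. Then $(y^g,x^g)$ is admissible and $q_\Gamma=1/J$. ∎

### 4.3 The right action

**Theorem 10.** Suppose each $x_k$ is a fixed word fitting $y_k$, and $(y_k,x_k)\to(Y,X)$. Then there is an integer $M\le L$ such that, almost surely, the law of $X$ given $Y$ is uniform on $M$ points.

*Proof.* The function $q_\Gamma$ is left-invariant, so it is constant by ergodicity. By Proposition 8, the conditional law of $X|_\Gamma$ is uniform on $M\le L$ points. By invariance the same holds on every *column* $\Gamma\times\{\beta\}$.

Let $Z_\beta$ be the event that $X$ and $X'$ agree on column $\beta$. It suffices to show that $Z_\beta=Z_1$ almost surely for every $\beta$, since then $q_\Lambda=q_\Gamma=1/M$.

Fix $i$ and put $W=\Gamma\times K_i$. Given $Y$, the pattern $X|_W$ is an array with $b$ columns, each taking at most $L$ values. Each row lies in a prescribed reordering of $B$.

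We count such arrays by the tree argument of [GGR]. Give a set of arrays a potential, namely the sum over columns of the number of values that column takes. Initially this is at most $Lb$. If the set has two distinct members, split it according to the value of a row in which they differ. There are at most $2^{4L/\theta}$ parts. Each part has potential smaller by at least $\theta b$, because a member of another part differs from all its members in $\theta b$ fixed entries of that row. So the recursion has depth at most $L/\theta$, and there are at most $L'$ arrays.

The function $q_W$ is also left-invariant. Hence $X|_W$ is conditionally uniform on $M'\le L'$ points.

Let $A$ be a non-null Boolean combination of the events $Z_\beta$, $\beta\in K_i$. Then $\Pr[A\mid Y,X]$ is left-invariant, hence constant, and it is a multiple of $1/M'$. So $\Pr[A]\ge1/M'$. The algebra generated by these events therefore has at most $M'<p$ non-null atoms.

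The $p$-group $1\times K_i$ permutes these atoms, so it fixes each of them. It also permutes the events $Z_\beta$, $\beta\in K_i$, transitively. Thus these events coincide up to null sets. So $Z_1$ is invariant under every $1\times K_i$, and hence under $1\times\Gamma$. ∎

## 5. Transferring a solution to another word

In this section $s\to\infty$, and "almost all" means a $1-o(1)$ fraction. Let $\mathcal K$ be the union of all the groups $K_i\times1$ and $1\times K_i$. Extend a function $\sigma:\mathcal K\times G_s\to\mathrm{Sym}(M)$ to formal products by
$$\sigma(\omega_r\cdots\omega_1,g)=\sigma(\omega_r,\omega_{r-1}\cdots\omega_1g)\cdots\sigma(\omega_1,g).$$

**Lemma 11.** Let $M\le L$. Suppose that any two fixed products representing the same element of $\Lambda$ have the same $\sigma$-value at almost all $g$. Then there is $\varphi:G_s\to\mathrm{Sym}(M)$ with $\sigma(\omega,g)=\varphi(\omega g)\varphi(g)^{-1}$ for all $\omega\in\mathcal K$ and almost all $g$.

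*Proof.* For almost all cosets $v=K_ig_0$, every multiplication relation of $K_i$ holds at every point of $v$. Call these cosets good. On a good coset put $\varphi_v(kg_0)=\sigma(k,g_0)$. Then
$$\sigma(k,g)=\varphi_v(kg)\varphi_v(g)^{-1}\qquad(k\in K_i,\ g\in v).$$

For adjacent good cosets $u,v$, the permutation $\chi(u,v)=\varphi_u(g)^{-1}\varphi_v(g)$ does not depend on $g\in u\cap v$. Define $\chi$ to be the identity on other edges. Its product around any triangle of good cosets is the identity. By Fact A, $\chi(u,v)=\psi(u)\psi(v)^{-1}$ on almost all edges.

So for almost all $g$, the value $\varphi_v(g)\psi(v)$ is the same for all $n+1$ cosets $v\ni g$. Call it $\varphi(g)$, and define $\varphi$ arbitrarily elsewhere. This proves the claim for $\omega\in K_i\times1$.

For $\omega\in1\times K_i$ put $\pi(g)=\varphi(\omega g)^{-1}\sigma(\omega,g)\varphi(g)$. Since $\omega$ commutes with the left action, $\pi(ug)=\pi(g)$ for all $u\in\bigcup_jU_j$ and almost all $g$. Apply Lemma 4(a) to the indicators of the level sets of $\pi$. It shows that $\pi$ equals a single permutation $\pi_0$ at almost all $g$.

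The relation $\omega^b=1$ gives $\pi_0^b=1$. Since $b$ is a power of $p$ and $p>M$, we get $\pi_0=1$. ∎

**Theorem 12.** Suppose $x_k$ fits $y_k$, $(y_k,x_k)\to(Y,X)$, and $y'_k\to Y$. Then along a subsequence there are words $x_k'$ over $\Sigma$ with $(y'_k,x'_k)\to(Y,X)$. The words $y_k$ and $y_k'$ need not have the same length.

*Proof.* List the points given by Theorem 10 in lexicographic order as $\xi_1(Y),\dots,\xi_M(Y)$. By invariance there are permutations $\sigma(\omega,Y)$ such that, almost surely,
$$\omega\,\xi_a(Y)=\xi_{\sigma(\omega,Y)a}(\omega Y).$$
They satisfy $\sigma(\omega\omega',Y)=\sigma(\omega,\omega'Y)\sigma(\omega',Y)$. Put $v(Y,a)=\xi_a(Y)(1)$. Then
$$\xi_a(Y)(\omega)=v(\omega Y,\sigma(\omega,Y)a).\tag{4}$$

The measurable function $\Phi(Y)=\bigl(v(Y,\cdot),(\sigma(\omega,Y))_{\omega\in\mathcal K}\bigr)$ takes finitely many values. So for each $r$ it agrees, with probability at least $1-1/r$, with a function $\Phi_r$ of finitely many coordinates.

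Attach to each coordinate $g$ of $y_k'$ the value $\Phi_r((y'_k)^g)$, and denote its components by $v_k(g,\cdot)$ and $\sigma_k(\omega,g)$. If $r=r(k)\to\infty$ slowly enough, these enlarged words converge to $(Y(\omega),\Phi(\omega Y))_{\omega\in\Lambda}$. In particular $\sigma_k$ satisfies the hypothesis of Lemma 11. Take $\varphi_k$ from that lemma and define
$$x_k^a(g)=v_k(g,\varphi_k(g)a),\qquad a=1,\dots,M.$$

Write any fixed $\omega\in\Lambda$ as a product over $\mathcal K$. For almost all $g$,
$$x_k^a(\omega g)=v_k\bigl(\omega g,\ \sigma_k(\omega,g)\varphi_k(g)a\bigr).$$
If $a$ is uniform, then $\varphi_k(g)a$ is uniform and independent of $g$. So by (4), the average over $a$ of the laws of $(y_k',x_k^a)^g$ converges to the law of $(Y,X)$.

Pass to a subsequence on which each of the $M$ laws converges. Their limits are invariant, and their average is ergodic. An ergodic law is extreme among invariant laws, so each limit is the law of $(Y,X)$. Take $x_k'=x_k^1$. ∎

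## 6. Proofs of Theorems 1 and 2

### 6.1 The final code

We apply the transformation of Alon, Edmonds and Luby [AEL]. Fix $R,\varepsilon$ and an integer $\ell_0$; Theorem 1 uses $\ell_0=1$. Put $\theta'=\varepsilon/3$ and $R'=R+\theta'$. Choose $\gamma$ with $R'(1-\gamma)>R$, and let $\ell=\lceil2^{4\ell_0/\theta'}\rceil$. Make choices 1–4 of Section 3.1, and put
$$\delta'=\min\{\delta,\ \delta_0/(4|\bar G|)\}.$$

Take a $\theta'\sqrt{\delta'}$-expanding list $t_1,\dots,t_D$ in $\Gamma$. Chebyshev's inequality gives:

$(**)$ If $S\subseteq G$ has density at least $R+\varepsilon$, then all but a $\delta'$ fraction of $h\in G$ have $t_ih\in S$ for at least $(R'+\theta')D$ indices $i$.

Only now choose $m$ large. Let $w=\lceil md^2/(R'D)\rceil$. Let $E:\Sigma^{d\times d}\to(\mathbb F_2^w)^D$ be given by Lemma 5 with parameters $R',\theta',\ell_0$. Define
$$\operatorname{Enc}(c)(g)=\bigl(E(c(t_i^{-1}g))_i\bigr)_{i\le D},\qquad \mathcal C=\operatorname{Enc}(\mathcal O).$$
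Thus symbol $i$ of $E(c(h))$ is stored at position $t_ih$. The block length is $N=|G_s|$, and the rate exceeds $R$ for large $m$. All ingredients other than $G_s$ have constant size, so the family is explicit.

**Part (a).** Suppose $\operatorname{Enc}(c)$ vanishes on an $R+\varepsilon$ fraction of positions. By $(**)$ and Lemma 5(i), $c$ vanishes on a $1-\delta'$ fraction, so $c=0$. This proves the distance bound.

Now suppose each position has a list of $\ell_0$ symbols. For each $h$, apply Lemma 5(ii) to the lists at $t_1h,\dots,t_Dh$. This gives a *derived list* of at most $\ell$ candidates for $c(h)$, and by projection a list for each slice. Suppose $\operatorname{Enc}(c)$ lies in the original lists on an $R+\varepsilon$ fraction of positions. Then by $(**)$ every slice of $c$ fits its derived lists. By Corollary 9 there are at most $L^{d^2}$ such codewords.

**Part (b).** Given $y$, gather the $D$ symbols belonging to each $h$. Apply a fixed linear left inverse of $E$ to obtain $c^0(h)$. Check that each gathered block lies in the image of $E$, and that $c^0$ satisfies the checks of $\mathcal O$. Each of these $O(N)$ checks reads $O(1)$ symbols. If $v$ of them fail, Lemma 6 puts $y$ within $O(v)$ changes of $\mathcal C$. So a uniformly random check is the required test.

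### 6.2 Estimating the distance

From now on, attach the label $\bar g$ to each symbol $y(g)$ of a received word.

**Proposition 13.** For every $\tau>0$ there are a finite $W\subset\Lambda$, a number $\zeta>0$ and an integer $s_0$ with the following property. Let $y,y'$ be received words on $G_s,G_{s'}$ with $s,s'\ge s_0$. If the laws of $y^g|_W$ and $(y')^g|_W$ are within $\zeta$ in total variation, then $|\Delta(y)-\Delta(y')|\le\tau$.

*Proof.* Suppose not. By compactness there are sequences $y_k,y_k'$ with the same limit and with $\Delta(y_k)+\tau<\Delta(y_k')\le\rho$. Let $\operatorname{Enc}(c_k)$ be a nearest codeword to $y_k$. Its distance from $y_k$ is $\Delta(y_k)<\rho$.

Attach the derived lists to $y_k$ and $y'_k$. These are computed from a fixed finite window, so the two sequences still have a common limit $Y$. Pass to a subsequence on which $(y_k,c_k)$ converges.

Every slice of $c_k$ fits its lists. Apply Theorem 12 to the $d^2$ slices in turn, each time treating the slices already transferred as part of the list word. Along a subsequence, this gives arrays $c_k'$ such that $(y_k',c_k')$ and $(y_k,c_k)$ have the same limit.

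Each check of $\mathcal O$ is determined by the label at a point, and reads a fixed finite window around that point. So $c_k'$ violates an $o(1)$ fraction of checks. By Lemma 6, we may change an $o(1)$ fraction of its symbols and assume $c_k'\in\mathcal O$.

Finally, $\operatorname{dist}(y,\operatorname{Enc}(c))$ is the mean of a fixed function of a finite window of $(y,c)^g$. Therefore
$$\Delta(y_k')\le\operatorname{dist}(y_k',\operatorname{Enc}(c_k'))=\operatorname{dist}(y_k,\operatorname{Enc}(c_k))+o(1)=\Delta(y_k)+o(1),$$
a contradiction. ∎

**Part (c).** If $s<s_0$, read the whole word. Otherwise choose constantly many uniform $g$, and read $y$ on each set $Wg$. There are finitely many patterns on $W$. So with probability at least $2/3$, their empirical distribution is within $\zeta/2$ of the true one.

For each of the finitely many possible empirical distributions, fix in advance a word $y'$ on some $G_{s'}$, $s'\ge s_0$, whose pattern law is within $\zeta/2$ of it. Output $\Delta(y')$, or $0$ if no such word exists. By Proposition 13, the output is within $\tau$ of $\Delta(y)$ whenever the sample is accurate. This completes the proof of Theorem 1. ∎

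### 6.3 Binary codes

For all large message lengths there are binary linear codes of rate $\Omega(\varepsilon^2)$ and distance at least $(1-\varepsilon)/2$ that are list-decodable to that radius with a constant list size $\ell_0(\varepsilon)$ [ZP]. Run Section 6.1 with this $\ell_0$, and with both $R$ and $\varepsilon$ there replaced by $\varepsilon/2$. Encode each symbol with such a binary code. The result has rate $\Omega(\varepsilon^3)$ and distance at least $(1-\varepsilon)^2/2\ge1/2-\varepsilon$.

Suppose a word is within $1/2-\varepsilon$ of a codeword. By Markov's inequality, at least an $\varepsilon$ fraction of its blocks are within $(1-\varepsilon)/2$ of the correct block. List-decoding each block therefore gives lists of size $\ell_0$ to which Section 6.1 applies.

Regard blocks as symbols, and measure distance by their bitwise Hamming distance. The derived lists and the distance to an encoding are still computed from fixed finite windows. So the proofs of (a) and (c) apply unchanged. For (b), add the checks of the binary inner code.

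Let $z$ be the fraction of coordinates on which the whole code vanishes. The mean weight of a codeword is $(1-z)/2$, so $z\le2\varepsilon+o(1)$. Averaging over codewords shows that every word is within $(1+z)/2\le1/2+\varepsilon+o(1)$ of the code. Hence $\operatorname{dist}(y,\mathcal C)-\Delta(y)\le2\varepsilon+o(1)$ for every $y$. Taking $\tau=\varepsilon/2$ proves Theorem 2. ∎

## 7. Proof of Theorem 3

Positions are matrices of $O(\log N)$ bits, streamed in lexicographic order. The estimator of Theorem 1(c) is non-adaptive, so it runs in one pass and $O(\log N)$ space. Repetition makes its failure probability a small constant.

Put $\beta_0=\delta_0/(4D|\bar G|)$. Run the estimator with precision a sufficiently small multiple of $\tau\min(\beta_0,\rho)$. It either gives a multiplicative estimate or shows that $e:=N\operatorname{dist}(y,\mathcal C)\le\beta_0N$. In parallel we run the following algorithm, which handles the latter case.

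**A local description of the errors.** The word $c^0$ of Section 6.1 differs from the correct outer codeword in at most $De\le\delta_0|H|/4$ positions. Apply $r$ rounds of alternating decoding [Ze] to each of its constituent words for $\mathcal T_{\rm left}$. In each round, every vertex on one side subtracts a fixed minimum-weight vector having its current syndrome. By $(*)$, each round divides the number of vertices carrying errors by at least four.

Re-encode the result and subtract it from $y$ to obtain $\hat e$. For a large constant $r$, the support of $\hat e$ has size $(1\pm\tau/3)e$.

All corrections depend only on syndromes. So $\hat e(g)$ is a function of a vector $z_g\in\mathbb F_2^{O(1)}$ of nearby parity-check values, and it vanishes if $z_g=0$. The map $y\mapsto z$ is linear and vanishes on $\mathcal C$. Each symbol of $y$ affects $O(1)$ entries of $z$. Hence $|\operatorname{supp}z|=O(e)$.

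**The sketch.** For each $j=0,\dots,\lceil\log_2N\rceil$, sample positions pairwise independently with probability $2^{-j}$. Work over a field of characteristic two and size $\operatorname{poly}(N)$. For a large constant $T$, maintain $2T$ Reed–Solomon syndrome values of the sampled part of $z$, together with a random polynomial fingerprint of it, as in [RU]. These linear sketches take $O(\log^2N)$ bits in total.

The syndrome recovers the sampled vector whenever it has at most $T$ nonzero entries. The fingerprint detects an incorrect recovery, except with probability $1/N$. Take the least $j$ for which recovery succeeds. Output $2^j/N$ times the number of sampled $g$ with $\hat e(g)\ne0$.

Let $j^*$ be least with $2^{-j^*}|\operatorname{supp}z|\le T/2$. Recovery succeeds at level $j^*$ with probability $1-O(1/T)$. At level $0$ the count is exact. For $1\le j\le j^*$, the expected count is $\Omega(2^{j^*-j}T)$. By Chebyshev's inequality and a geometric sum, all these counts are within a factor $1\pm\tau/3$ of their means, except with probability $O_\tau(1/T)$. Choosing $T$ large proves the theorem. ∎
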